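\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\rest}{{\restriction}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\ult}{\mathrm{ult}}
\newcommand{\Full}{\mathrm{Full}}
\newcommand{\RK}{\mathrm{RK}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cI}{\mathscr I}
\newcommand{\cH}{\mathscr H}
\newcommand{\bV}{\mathbf V}

\begin{document}

\title{There may be an $\aleph_1$-generated ultrafilter and no $P$-point}
\author{Claude}
\date{Autonomous unpublished manuscript}

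\begin{abstract}
We prove the consistency of ``$\mathfrak u=\aleph_1$ and there are no $P$-points'', which solves a problem of Nyikos. Following Shelah, we use $\diamondsuit_{\aleph_1}$ and well founded trees to build a $Q$-point $U$ with no $P$-point below it. We then isolate a property of forcing notions which implies that $U$ generates an ultrafilter in the extension. This property is preserved by countable support iterations, and it holds for a forcing which permanently destroys a given $P$-point.
\end{abstract}

\maketitle

\section{Introduction}

A non-principal ultrafilter on $\omega$ is a \emph{$P$-point} if each of its countable subfamilies has a pseudo-intersection in it. The cardinal $\mathfrak u$ is the least number of sets generating a non-principal ultrafilter on $\omega$. The usual way to obtain $\mathfrak u=\aleph_1<2^{\aleph_0}$ is to start from CH and run a countable support (CS) iteration which \emph{preserves} some $P$-point, meaning that it still generates an ultrafilter in the extension. The background for this paper is the following.

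\begin{fact}\label{background}
\leavevmode
\begin{enumerate}[(A)]
\item If all iterands of a CS iteration of proper forcings preserve a given $P$-point, then so does the limit (Blass and Shelah \cite{BS}).
\item Consistently there is no $P$-point, and consistently there is exactly one up to isomorphism (Shelah; see \cite{Wi} and \cite[Ch.~VI, \S4 and Ch.~XVIII, \S4]{Shf}).
\item There are no $P$-points after adding $\aleph_2$ Silver reals to a model of CH (Chodounsk\'y and Guzm\'an \cite{CG}; see also \cite{CGV}). Silver forcing adds a splitting real, so it preserves no ultrafilter.
\item A non-principal ultrafilter generated by fewer than $\mathfrak d$ sets is a $P$-point (Ketonen \cite{Ke}).
\end{enumerate}
\end{fact}

Some other ultrafilters are easy to preserve, such as the Fubini square of a $P$-point under Sacks forcing (see the discussion in \cite{CGH}). But then the $P$-point is preserved too. This leads to two questions, which are Questions 1.4 and 1.2 of \cite{Sh980}. For the first see also \cite[Question 50]{HvM}, and for the second \cite[3.13]{Sh666}.

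\begin{question}[Nyikos]\label{nyikos}
Can $\mathfrak u=\aleph_1$ hold in a model without $P$-points?
\end{question}

\begin{question}[Shelah]\label{shelah}
Is there a preservation theory for CS iterations which applies to ultrafilters far from $P$-points?
\end{question}

The closest earlier work is Shelah's paper \cite{Sh980}. Its main results (Theorems 3.7 and 3.9, Proposition 3.10) construct, from CH and from $\diamondsuit_{\aleph_1}$, systems of well founded trees which yield $Q$-points with no $P$-point Rudin--Keisler below them. Its Claim 4.10 concerns preserving such an ultrafilter by Suslin proper forcings which are fixed in advance. A general iteration theorem and a solution of Question~\ref{nyikos} are announced there for a sequel, and we know of no proof of either in the literature. We prove the following.

\begin{theorem}\label{mainA}
Assume $\diamondsuit_{\aleph_1}$. There is a $Q$-point $U$, with no $P$-point Rudin--Keisler below it, such that for every selective ultrafilter $E$, every CS iteration of $E$-faithful forcing notions preserves $U$.

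Sacks forcing is $E$-faithful. For every $P$-point $D$ with $E\not\le_{\RK}D$ there is an $E$-faithful forcing after which $D$ cannot be extended to a $P$-point in any ${}^\omega\omega$-bounding extension.
\end{theorem}

\begin{theorem}\label{mainB}
If {\rm ZFC} is consistent, then so is {\rm ZFC} together with ``$\mathfrak u=\aleph_1$, $2^{\aleph_0}=\aleph_2$, and there is no $P$-point''.
\end{theorem}

Faithfulness is defined in \ref{faithful}. The main points of the argument are:
\begin{enumerate}[(A)]
\item $U$ is an increasing union of $\aleph_1$ filters coded by well founded trees, and the sequence of codes has a guessing property in the style of Ostaszewski's $\clubsuit$ (Section~2).
\item A selective ultrafilter $E$ turns each code into an ultrafilter. So a new set of integers induces a subset of $\omega_1$, which we measure by an ultrafilter on $\omega_1$. Faithfulness lets us reflect this measurement to infinitely many countable models at once, and the guessing property then decides the new set (Section~3).
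\item $E$-faithfulness is preserved by CS iterations (Section~4).
\item Shelah's forcing for destroying one $P$-point is faithful (Section~5).
\item $U$ does not depend on $E$. In an iteration of length $\omega_2$ which destroys all $P$-points, each proper initial segment spares some selective ultrafilter of the ground model, and therefore preserves $U$ (Section~6).
\end{enumerate}

Several ingredients are borrowed. Building $U$ from well founded trees under $\diamondsuit_{\aleph_1}$ is the idea of \cite{Sh980}, and names for extensions of ground model ultrafilters occur in a game there (Definition 4.8). The limit step of Lemma~\ref{one} is modelled on the proof of Fact~\ref{background}(A). Lemma~\ref{many} follows the proof that $\omega$-properness is iterable \cite[Ch.~V]{Shf}. The forcing and the game of Section~5 come from \cite[Ch.~XVIII, \S4]{Shf}; our form of the forcing is the one in Stepr\=ans' lectures \cite{St}.

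\begin{remark}
Our sequences of codes are simpler than the ultra systems of \cite{Sh980}, and we make no claim about preserving arbitrary ultra systems. We answer Question~\ref{shelah} in the second form suggested in \cite{Sh666}: what passes through limits is preservation of $U$ together with an additional property. The questions of van Douwen and of Dow listed in \cite{Sh980} are not settled here.
\end{remark}

\section{Filters coded by well founded trees}

\begin{notation}
Ultrafilters on $\omega$ are non-principal, except for those of the form $\ult_E(b)$ below, which may be principal. ``Almost all'' means all but finitely many, and $\subseteq^*$ is inclusion modulo a finite set. We put $h(D)=\{X:h^{-1}[X]\in D\}$, and $E\le_{\RK}D$ means that $E=h(D)$ for some $h:\omega\to\omega$. An ultrafilter is a \emph{$Q$-point} if every finite-to-one function is one-to-one on one of its members. It is \emph{selective} if it is both a $P$-point and a $Q$-point.

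In forcing, $q\le p$ means that $q$ is stronger. An extension of $\bV$ is \emph{bounding} if each of its functions from $\omega$ to $\omega$ is everywhere below a function in $\bV$. For an ultrafilter $E\in\bV$, we write $\hat E$ for the filter it generates in the extension under discussion.
\end{notation}

The following facts are standard; see \cite{BJ}.

\begin{fact}\label{sel}
\leavevmode
\begin{enumerate}
\item If $E$ is selective and $A_j\in E$ for $j<\omega$, then there is $A\in E$ such that $l\in A_j$ whenever $j<l$ are both in $A$. Hence, if $A_a\in E$ for all finite $a\subseteq\omega$, there is $Z\in E$ such that $l\in A_{Z\cap l}$ for all $l\in Z$.
\item Under CH there are $2^{\aleph_1}$ selective ultrafilters. So for every $D$, one of them is not $\le_{\RK}D$.
\item Suppose a proper bounding forcing preserves $E$. If $E$ is a $P$-point, or a $Q$-point, then so is $\hat E$.
\end{enumerate}
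\end{fact}

\begin{definition}
The class of \emph{codes} is the least class which contains every $n<\omega$ and every sequence $\langle b_l:l<\omega\rangle$ of codes. Let $Z\subseteq\omega$ be infinite and let $E$ be an ultrafilter on $\omega$. By recursion on a code $b$ we define a proper filter $\fil(b)$ on $\omega$, an ultrafilter $\ult_E(b)$ on $\omega$, and a code $b|Z$.
\begin{enumerate}[(a)]
\item If $b=n$, then $\fil(b)=\ult_E(b)=\{X\subseteq\omega:n\in X\}$ and $b|Z=b$.
\item If $b=\langle b_l:l<\omega\rangle$, then
\begin{align*}
\fil(b)&=\{X:X\in\fil(b_l)\text{ for almost all }l\},\\
\ult_E(b)&=\{X:\{l:X\in\ult_E(b_l)\}\in E\},
\end{align*}
and $b|Z$ is $\langle b_l|Z:l\in Z\rangle$, reindexed by $\omega$ in increasing order.
\end{enumerate}
We write $b\preceq c$ if $\fil(b)\supseteq\fil(c)$.
\end{definition}

Thus a code $b$ is a well founded tree $T_b\subseteq{}^{\omega>}\omega$ whose leaves are labelled by integers and whose other nodes have all $\omega$ immediate successors. Labels may be repeated. In an extension, $\fil(b)$ is computed anew from $b$.

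\begin{observation}\label{codes}
Let $b,c$ be codes.
\begin{enumerate}
\item If $b=\langle b_l:l<\omega\rangle$ and $b_l\preceq c$ for almost all $l$, then $b\preceq c$.
\item If $Z'\subseteq^*Z$ are infinite, then $b|Z'\preceq b|Z$. In particular $b|Z\preceq b$.
\item If $E$ is a $P$-point and $X\in\ult_E(b)$, then $X\in\fil(b|Z)$ for some $Z\in E$.
\item If $b\in\bV$, then in a bounding extension of $\bV$ every member of $\fil(b)$ includes a member of $\fil(b)^{\bV}$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (1) is immediate, and (2) follows by induction on $b$.

(3) We use induction, the case of an integer being trivial. Let $L=\{l:X\in\ult_E(b_l)\}\in E$. For $l\in L$ choose $Z_l\in E$ with $X\in\fil(b_l|Z_l)$. Take $Z\in E$ with $Z\subseteq L$ and $Z\subseteq^*Z_l$ for all $l\in L$. By (2), $X\in\fil(b_l|Z)$ for all $l\in Z$.

(4) For $h:T_b\to\omega$ let $A_h$ be the set of labels of those leaves $t$ which satisfy $t(i)\ge h(t\rest i)$ for all $i<|t|$. By induction on $b$, $X\in\fil(b)$ if and only if $A_h\subseteq X$ for some $h$. Increasing $h$ shrinks $A_h$, so $h$ can be taken in $\bV$.
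\end{proof}

Call $b$ \emph{free} if $\fil(b)$ contains all cofinite sets.

\begin{lemma}\label{selector}
If $b$ is free and $f:\omega\to\omega$ is finite-to-one, then there is $c\preceq b$ such that $f$ is one-to-one on a member of $\fil(c)$.
\end{lemma}

\begin{proof}
Say that $S$ is \emph{$b$-positive} if $\omega\setminus S\notin\fil(b)$. We make two claims, both proved by induction on $b$.

First, if $S$ is $b$-positive, then $S\in\fil(c)$ for some $c\preceq b$.

[Why? For an integer take $c=b$. Otherwise $S$ is $b_l$-positive for infinitely many $l$. Let $c$ list the corresponding codes $c_l\preceq b_l$.]

Second, if $b$ is free, there is a countable family $\mathscr A$ of infinite sets such that every $X\in\fil(b)$ almost includes a member of $\mathscr A$.

[Why? A free $b$ is a sequence $\langle b_l:l<\omega\rangle$. If infinitely many $b_l$ are free, take the union of their families. Otherwise, for almost all $l$ there is $n_l$ such that $\{n_l\}$ is $b_l$-positive. Each $X\in\fil(b)$ contains $n_l$ for almost all $l$. As $b$ is free, the set of the $n_l$ is infinite, and it can be the only member of $\mathscr A$.]

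Now choose a set $S$ on which $f$ is one-to-one and which meets every member of $\mathscr A$ in an infinite set. Then $S$ is $b$-positive, and the first claim applies.
\end{proof}

\begin{definition}\label{guessing}
A sequence of codes $\bar B=\langle B_\alpha:\alpha<\omega_1\rangle$ is \emph{guessing} if:
\begin{enumerate}[(a)]
\item $B_0=\langle n:n<\omega\rangle$, and $B_\alpha\preceq B_\beta$ for $\beta<\alpha$;
\item every finite-to-one function is one-to-one on a member of some $\fil(B_\alpha)$;
\item whenever $c_\alpha\preceq B_\alpha$ for all $\alpha<\omega_1$, there are countable ordinals $\delta$ and $\alpha_0<\alpha_1<\cdots$ such that $B_\delta=\langle c_{\alpha_m}:m<\omega\rangle$.
\end{enumerate}
We put $U(\bar B)=\bigcup_{\alpha<\omega_1}\fil(B_\alpha)$. This is a proper filter containing the cofinite sets.
\end{definition}

\begin{theorem}\label{exists}
If $\diamondsuit_{\aleph_1}$ holds, there is a guessing sequence.
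\end{theorem}

\begin{proof}
By CH there are $\aleph_1$ codes. So there are sequences of codes $\langle c^\delta_\alpha:\alpha<\delta\rangle$, for $\delta<\omega_1$, such that every $\omega_1$-sequence of codes extends $\langle c^\delta_\alpha:\alpha<\delta\rangle$ for stationarily many $\delta$. List the finite-to-one functions as $\langle f_\alpha:\alpha<\omega_1\rangle$.

Obtain $B_{\alpha+1}$ by applying Lemma~\ref{selector} to $B_\alpha$ and $f_\alpha$. At a limit $\delta$, fix an increasing sequence $\langle\alpha_m:m<\omega\rangle$ cofinal in $\delta$. If $c^\delta_\alpha\preceq B_\alpha$ for all $\alpha<\delta$, let $B_\delta=\langle c^\delta_{\alpha_m}:m<\omega\rangle$. If not, let $B_\delta=\langle B_{\alpha_m}:m<\omega\rangle$. Clause (a) is maintained by Observation~\ref{codes}(1), and clauses (b) and (c) hold by construction.
\end{proof}

\section{Faithful forcing notions}

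Throughout this section and the next, $E$ is a selective ultrafilter. A \emph{model} is a countable elementary submodel of $(\cH(\chi),\in)$, where $\chi$ is a large regular cardinal. Recall that if $G$ contains an $(N,\bbQ)$-generic condition, then $N[G]$ is a model in $\bV[G]$ and $N[G]\cap\bV=N$.

\begin{definition}
Let $W$ be an ultrafilter on $\omega_1$, not necessarily uniform.
\begin{enumerate}
\item A \emph{$W$-probe} is a pair $(N,\gamma)$, where $N$ is a model containing $E$ and $W$, $\gamma:\omega\to N\cap\omega_1$, and $\gamma^{-1}[Y]\in E$ for every $Y\in W\cap N$.
\item A \emph{chain} is a sequence $\langle(N_m,\gamma_m):m<\omega\rangle$ of $W$-probes with $(N_m,\gamma_m)\in N_{m+1}$ for all $m$.
\item Let $(N,\gamma)$ be a $W$-probe, let $\bbQ\in N$ be a proper forcing, and let $\dot W\in N$ be a $\bbQ$-name for an ultrafilter on $\omega_1$ extending $W$. A condition $q$ is \emph{faithful to} $(N,\gamma)$ if it is $(N,\bbQ)$-generic and
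\[q\Vdash\text{``}\gamma^{-1}[Y]\in\hat E\text{ for every }Y\in\dot W\cap N[\dot G]\text{''}.\]
It is faithful to a chain if it is faithful to every member of the chain.
\end{enumerate}
\end{definition}

\begin{definition}\label{faithful}
A forcing notion $\bbQ$ is \emph{$E$-faithful} if:
\begin{enumerate}[(a)]
\item $\bbQ$ is proper and bounding, and preserves $E$;
\item for every ultrafilter $W$ on $\omega_1$ there are a $\bbQ$-name $\dot W$ for an ultrafilter on $\omega_1$ extending $W$, and a set $x$, such that the following holds for all large enough regular $\chi$. For every chain of $W$-probes with $\bbQ,\dot W,x\in N_0$, every $p\in\bbQ\cap N_0$ has an extension faithful to the chain.
\end{enumerate}
In an extension which preserves $E$, ``$E$-faithful'' means $\hat E$-faithful.
\end{definition}

\begin{observation}\label{probes}
\leavevmode
\begin{enumerate}
\item For every model $N$ containing $E$ and $W$ there is a $W$-probe $(N,\gamma)$ such that $\gamma^{-1}[Y]$ is cofinite for all $Y\in W\cap N$.
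\item Every probe is the first member of a chain. So clause (b) of \ref{faithful} applies to single probes as well.
\item The set of conditions faithful to $(N,\gamma)$ is open, contains every condition below which it is predense, and belongs to every model containing $(N,\gamma)$.
\item If $\bbQ$ satisfies \ref{faithful}(a) and $G$ contains a condition faithful to a chain, then in $\bV[G]$ the pairs $(N_m[G],\gamma_m)$ form a chain of $\dot W[G]$-probes with respect to $\hat E$.
\end{enumerate}
\end{observation}

\begin{proof}
For (1), list $W\cap N$ as $\langle Y_k:k<\omega\rangle$ and pick $\gamma(l)\in N\cap Y_0\cap\dots\cap Y_l$. Part (2) follows from (1). Parts (3) and (4) follow from the definitions, since a model containing $N$ includes $N$.
\end{proof}

\begin{theorem}\label{preserve}
If $\bar B$ is guessing and $\bbQ$ is $E$-faithful, then $U(\bar B)$ generates an ultrafilter in every $\bbQ$-generic extension.
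\end{theorem}

\begin{proof}
Fix an ultrafilter $W$ on $\omega_1$ containing all co-countable sets, and let $\dot W,x$ be as in \ref{faithful}(b). Let $p\in\bbQ$, let $\dot X$ name a subset of $\omega$, and let $\dot Y$ name the set
\[\{\beta<\omega_1:\dot X\in\ult_{\hat E}(B_\beta)\}.\]
Replacing $\dot X$ by its complement replaces $\dot Y$ by its complement. So, after strengthening $p$, we may assume that $p\Vdash\dot Y\in\dot W$. We shall find $q\le p$ forcing that $\dot X$ includes a member of $U(\bar B)$.

By recursion on $\alpha<\omega_1$ choose probes $(N_\alpha,\gamma_\alpha)$ as in Observation~\ref{probes}(1), such that $N_\alpha$ contains $\alpha$, all the earlier probes, and all the objects named so far. Put
\[b_\alpha=\langle B_{\gamma_\alpha(l)}:l<\omega\rangle\in N_{\alpha+1}.\]
Since $\omega_1\setminus\alpha\in W\cap N_\alpha$, we have $\gamma_\alpha(l)\ge\alpha$ for almost all $l$. Hence $b_\alpha\preceq B_\alpha$. Choose $Z_\alpha\in E$ almost included in every member of $E\cap N_{\alpha+1}$, and let $c_\alpha=b_\alpha|Z_\alpha$. Then $c_\alpha\preceq B_\alpha$.

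By \ref{guessing}(c) there are $\delta$ and $\alpha_0<\alpha_1<\cdots$ with $B_\delta=\langle c_{\alpha_m}:m<\omega\rangle$. The probes with indices in $\{\alpha_m,\alpha_m+1:m<\omega\}$, taken in increasing order, form a chain. Let $q\le p$ be faithful to it.

Let $G\ni q$ be generic and work in $\bV[G]$, where $\hat E$ is a $P$-point. Fix $\alpha=\alpha_m$. As $Y\in\dot W[G]\cap N_\alpha[G]$, we have
\[\{l:X\in\ult_{\hat E}(B_{\gamma_\alpha(l)})\}=\gamma_\alpha^{-1}[Y]\in\hat E.\]
That is, $X\in\ult_{\hat E}(b_\alpha)$. By Observation~\ref{codes}(2),(3) there is $Z\in E$ with $X\in\fil(b_\alpha|Z)$. By elementarity there is such a $Z$ in $N_{\alpha+1}[G]\cap\bV=N_{\alpha+1}$. Then $Z_\alpha\subseteq^*Z$, so $X\in\fil(c_\alpha)$.

This holds for every $m$, so $X\in\fil(B_\delta)$. By Observation~\ref{codes}(4), $X$ includes a member of $\fil(B_\delta)^{\bV}\subseteq U(\bar B)$.
\end{proof}

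\section{Preservation in CS iterations}

We use the following standard results; see \cite{Ab}, \cite[Ch.~III, VI]{Shf} and, for $P$-points, \cite{BS}.

\begin{fact}\label{iter}
Let $\langle\bbP_\xi,\dot\bbQ_\zeta:\xi\le\lambda,\zeta<\lambda\rangle$ be a CS iteration of proper forcings.
\begin{enumerate}
\item $\bbP_\lambda$ is proper. If all iterands are bounding, so is $\bbP_\lambda$. If $D$ is a $P$-point and each iterand preserves the ultrafilter generated by $D$, then $\bbP_\lambda$ preserves $D$.
\item Let $M$ be a model containing the iteration and $\xi\le\eta$. Suppose that $s\in\bbP_\xi$ is $(M,\bbP_\xi)$-generic and forces that $\dot p\in\bbP_\eta\cap M$ and $\dot p\rest\xi\in\dot G_\xi$. Then there is an $(M,\bbP_\eta)$-generic $s'$ with $s'\rest\xi=s$ and $s'\Vdash\dot p\in\dot G_\eta$.
\item Let $G_\eta$ be generic and $\xi_0<\xi_1<\dots<\eta$. If $r\in\bbP_\eta$ has support included in $\sup_n\xi_n$ and $r\rest\xi_n\in G_{\xi_n}$ for all $n$, then $r\in G_\eta$.
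\end{enumerate}
\end{fact}

\begin{notation}\label{setup}
In this section we fix such an iteration, in which every $\dot\bbQ_\xi$ is forced to be $E$-faithful. By Facts~\ref{iter}(1) and~\ref{sel}(3), each $\bbP_\xi$ is proper and bounding and forces that $\hat E$ is selective.

We also fix an ultrafilter $W$ on $\omega_1$, and define $\bbP_\xi$-names $\dot W_\xi$ for an increasing sequence of ultrafilters on $\omega_1$. Let $W_0=W$. In $\bV[G_\xi]$, apply \ref{faithful}(b) to $\bbQ_\xi$ and $W_\xi$. This gives $\dot W_{\xi+1}$ and a parameter $x_\xi$. At a limit $\xi$, let $\dot W_\xi$ name any ultrafilter extending $\bigcup_{\zeta<\xi}\dot W_\zeta$.

Let $x$ consist of the iteration and the sequences of names $\dot W_\xi$ and $\dot x_\xi$. Take $\chi$ large enough for all iterands in all the extensions $\bV[G_\xi]$. All models below contain $x$. Faithfulness of a condition in $\bbP_\xi$ refers to $\dot W_\xi$.
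\end{notation}

We treat a single probe first.

\begin{lemma}\label{one}
Let $(N,\gamma)$ be a $W$-probe, let $\xi\le\eta\le\lambda$ be in $N$, and let $p\in\bbP_\eta\cap N$.
\begin{enumerate}
\item If $u\in\bbP_\xi$ is faithful to $(N,\gamma)$ and $u\le p\rest\xi$, then there is $q\le p$ in $\bbP_\eta$, faithful to $(N,\gamma)$, with $q\rest\xi\le u$.
\item If $G_\xi$ contains $p\rest\xi$ and a condition faithful to $(N,\gamma)$, then there is $q\le p$ in $\bbP_\eta$, faithful to $(N,\gamma)$, with $q\rest\xi\in G_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof ``faithful'' means faithful to $(N,\gamma)$. For given $\xi$ and $\eta$, (2) follows from (1) by density. We prove (1) by induction on $\eta\in N$, and we may assume $\xi<\eta$.

\medskip\noindent\textbf{Case 1:} $\eta=\zeta+1$.

By the induction hypothesis there is a faithful $q'\le p\rest\zeta$ in $\bbP_\zeta$ with $q'\rest\xi\le u$. It forces that $(N[\dot G_\zeta],\gamma)$ is a $\dot W_\zeta$-probe. So it forces that $p(\zeta)$ has an extension in $\dot\bbQ_\zeta$ faithful to this probe. Append to $q'$ a name for such an extension.

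\medskip\noindent\textbf{Case 2:} $\eta$ is a limit ordinal.

For $\zeta\in N\cap\eta$, working in $\bV[G_\zeta]$, put
\[R_\zeta=\{r\in\bbP_\eta\cap N:r\rest\zeta\in G_\zeta\}.\]
Let $\dot Y\in N$ be a $\bbP_\eta$-name forced to be in $\dot W_\eta$. Say that $r\in R_\zeta$ \emph{promises $Z$ for $\dot Y$} if for every finite $a\subseteq Z$ some $r'\le r$ in $R_\zeta$ forces $\gamma[a]\subseteq\dot Y$. Here forcing means forcing with $\bbP_\eta$ over $\bV$. If $G_\zeta$ contains a faithful condition, then every $r\in R_\zeta$ has the following two properties.

\smallskip
$(*)_1$ For every dense open $\cI\subseteq\bbP_\eta$ in $N$, $r$ has an extension in $R_\zeta\cap\cI$.

[Why? By density, some $r'\le r$ in $\cI$ has $r'\rest\zeta\in G_\zeta$. By elementarity there is such an $r'$ in $N[G_\zeta]\cap\bV=N$.]

\smallskip
$(*)_2$ For every $\dot Y$ as above, $r$ promises some $Z\in E$ for $\dot Y$.

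[Why? For $r'\in R_\zeta$, let $Y(r')$ be the set of $\beta<\omega_1$ such that some $r''\le r'$ in $\bbP_\eta$ with $r''\rest\zeta\in G_\zeta$ forces $\beta\in\dot Y$. Then $Y(r')\in N[G_\zeta]$. If $G_\eta$ is generic, extends $G_\zeta$ and contains $r'$, then $\dot Y[G_\eta]\subseteq Y(r')$. As $W_\zeta\subseteq W_\eta$, it follows that $Y(r')\in W_\zeta$. Hence $\gamma^{-1}[Y(r')]\in\hat E$. Since each $\gamma(l)$ is in $N$, the witnesses $r''$ can be found in $N$. Thus for $\hat E$-many $l$, $r'$ has an extension in $R_\zeta$ forcing $\gamma(l)\in\dot Y$.

Now define $r_a\in R_\zeta$ for finite $a\subseteq\omega$, starting with $r_\emptyset=r$. Let $A_a\in\hat E$ be the set of $l$ above all members of $a$ for which $r_a$ has an extension in $R_\zeta$ forcing $\gamma(l)\in\dot Y$. For $l\in A_a$ let $r_{a\cup\{l\}}$ be such an extension, and for the other $l$ above $a$ let it be $r_a$. By Fact~\ref{sel}(1) there is $Z\in\hat E$ with $l\in A_{Z\cap l}$ for all $l\in Z$. Then $r_{Z\cap k}$ forces $\gamma[Z\cap k]\subseteq\dot Y$ for every $k$. Finally, shrink $Z$ to a member of $E$.]

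\smallskip
Back in $\bV$, choose:
\begin{itemize}
\item[--] ordinals $\xi=\xi_0<\xi_1<\cdots$ in $N\cap\eta$, cofinal in $N\cap\eta$;
\item[--] a list $\langle\cI_n:n<\omega\rangle$ of the dense open subsets of $\bbP_\eta$ which are in $N$;
\item[--] names $\dot Y_n\in N$ for members of $\dot W_\eta$, forced to be decreasing, such that every name in $N$ for a member of $\dot W_\eta$ is forced to include some $\dot Y_n$.
\end{itemize}
By $(*)_2$ we may strengthen $u$ so that, for some $Z_0\in E$, it forces that $p$ promises $Z_0$ for $\dot Y_0$. Let $M$ be a model containing $N,\gamma,u,Z_0$ and the three sequences. Choose $Z^*\in E$ almost included in every member of $E\cap M$, and $j_0$ with $Z^*\setminus j_0\subseteq Z_0$. Put $r_0=p$.

We shall define $(M,\bbP_{\xi_n})$-generic conditions $s_n$, with $s_0\le u$ and $s_{n+1}\rest\xi_n=s_n$, and $\bbP_{\xi_n}$-names for objects $r_n,Z_n,j_n$. The condition $s_n$ will force:
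\begin{enumerate}[(a)]
\item $G_{\xi_n}$ contains a faithful condition;
\item $r_n\in R_{\xi_n}$, $Z_n\in E\cap M$, $Z^*\setminus j_n\subseteq Z_n$, and $r_n$ promises $Z_n$ for $\dot Y_n$;
\item if $n>0$, then $j_n>j_{n-1}$, $r_n\le r_{n-1}$, $r_n\in\cI_{n-1}$, and $r_n$ forces
\[\gamma\big[Z^*\cap[j_{n-1},j_n)\big]\subseteq\dot Y_{n-1}.\]
\end{enumerate}
For $s_0$ take any $(M,\bbP_\xi)$-generic extension of $u$.

Given $s_n$, work in $\bV[G_{\xi_n}]$ with $s_n\in G_{\xi_n}$. For each $j<\omega$, by (b) and $(*)_1$, there is $r^j\le r_n$ in $R_{\xi_n}\cap\cI_n$ forcing $\gamma[Z_n\cap(j+1)]\subseteq\dot Y_n$. By part (2) for $\xi_n,\xi_{n+1}$, there is a faithful $u^j\le r^j\rest\xi_{n+1}$ in $\bbP_{\xi_{n+1}}$ with $u^j\rest\xi_n\in G_{\xi_n}$. By $(*)_2$ at $\xi_{n+1}$, we can strengthen $u^j$, keeping $u^j\rest\xi_n\in G_{\xi_n}$, and find $Z^j\in E$ such that
\[u^j\Vdash_{\bbP_{\xi_{n+1}}}\text{``$r^j$ promises $Z^j$ for $\dot Y_{n+1}$''}.\]
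These choices do not mention $Z^*$, and all their parameters are in $M[G_{\xi_n}]$. So we may take $\langle(r^j,u^j,Z^j):j<\omega\rangle$ in $M[G_{\xi_n}]$, and then its terms are in $M$. By Fact~\ref{sel}(1) and elementarity, there is $A\in E\cap M$ such that $l\in Z^j$ whenever $j<l$ are both in $A$. Pick $j\in Z^*$ with $j\ge j_n$ and $Z^*\setminus j\subseteq A$, and set
\[r_{n+1}=r^j,\qquad Z_{n+1}=Z^j,\qquad j_{n+1}=j+1.\]
Then $Z^*\setminus j_{n+1}\subseteq Z_{n+1}$. Clause (c) holds because $Z^*\setminus j_n\subseteq Z_n$. Back in $\bV$, apply Fact~\ref{iter}(2) to $s_n$ and a name for this $u^j$. We get $s_{n+1}$ forcing $u^j\in G_{\xi_{n+1}}$, and hence forcing (a) and (b) for $n+1$.

Let $s=\bigcup_n s_n$, viewed as a condition in $\bbP_\eta$, and let $G_\eta\ni s$ be generic. The $r_n$ decrease and have supports included in $N\cap\eta$. So $r_n\in G_\eta$ for all $n$, by Fact~\ref{iter}(3). By (c), $G_\eta$ meets every $\cI_n\cap N$, and $\gamma[Z^*\setminus j_n]\subseteq\dot Y_n[G_\eta]$ for every $n$. Thus $s$ is faithful and forces $p\in\dot G_\eta$. Any common extension $q$ of $s$ and $p$ is as required.
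\end{proof}

\begin{lemma}\label{many}
Let $\langle(N_m,\gamma_m):m<\omega\rangle$ be a chain of $W$-probes and let $\xi\le\eta\le\lambda$ be in $N_0$. Suppose that $s\in\bbP_\xi$ is faithful to the chain and forces that $\dot p\in\bbP_\eta\cap N_0$ and $\dot p\rest\xi\in\dot G_\xi$. Then there is $s'\in\bbP_\eta$, faithful to the chain, with $s'\rest\xi=s$ and $s'\Vdash\dot p\in\dot G_\eta$.
\end{lemma}

\begin{proof}
We use induction on $\eta$, for all chains at once. We may assume $\xi<\eta$.

\medskip\noindent\textbf{Case 1:} $\eta=\zeta+1$.

The induction hypothesis gives $s''\in\bbP_\zeta$, faithful to the chain, with $s''\rest\xi=s$ and $s''\Vdash\dot p\rest\zeta\in\dot G_\zeta$. It forces that the pairs $(N_m[\dot G_\zeta],\gamma_m)$ form a chain of $\dot W_\zeta$-probes, and that $\dot p(\zeta)\in N_0[\dot G_\zeta]$. Append to $s''$ a name for an extension of $\dot p(\zeta)$ faithful to this chain.

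\medskip\noindent\textbf{Case 2:} $\eta$ is a limit ordinal.

Choose $\xi=\xi_0<\xi_1<\cdots$ with $\xi_n\in N_n\cap\eta$, cofinal in $\bigcup_mN_m\cap\eta$. We define $s_n\in\bbP_{\xi_n}$ and $\bbP_{\xi_n}$-names $\dot p_n$, starting with $s_0=s$ and $\dot p_0=\dot p$, such that:
\begin{enumerate}[(a)]
\item $s_n$ is faithful to $(N_m,\gamma_m)$ for all $m\ge n$, and $s_{n+1}\rest\xi_n=s_n$;
\item $s_n$ forces that $\dot p_n\in\bbP_\eta\cap N_n$ and $\dot p_n\rest\xi_n\in\dot G_{\xi_n}$;
\item $s_{n+1}$ forces that $\dot p_{n+1}\le\dot p_n$ and that $\dot p_{n+1}$ is a condition of $\bbP_\eta$ faithful to $(N_n,\gamma_n)$.
\end{enumerate}
Given $s_n$, work in $\bV[G_{\xi_n}]$ with $s_n\in G_{\xi_n}$. By Lemma~\ref{one}(2) there is $p_{n+1}\le p_n$ in $\bbP_\eta$, faithful to $(N_n,\gamma_n)$, with $p_{n+1}\rest\xi_n\in G_{\xi_n}$. By Observation~\ref{probes}(3) and elementarity, we can take it in $N_{n+1}[G_{\xi_n}]\cap\bV=N_{n+1}$. Let $\dot p_{n+1}$ name it. To obtain $s_{n+1}$, apply the induction hypothesis to the ordinals $\xi_n,\xi_{n+1}$, the chain $\langle(N_m,\gamma_m):m>n\rangle$, the condition $s_n$ and the name $\dot p_{n+1}\rest\xi_{n+1}$.

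By Fact~\ref{iter}(3), $s'=\bigcup_ns_n$ forces that every $\dot p_n$ is in $\dot G_\eta$. By (c) and Observation~\ref{probes}(3), $s'$ is faithful to the chain.
\end{proof}

\begin{theorem}\label{iteration}
The limit of a CS iteration of $E$-faithful forcing notions is $E$-faithful.
\end{theorem}

\begin{proof}
Clause (a) of Definition~\ref{faithful} was noted in \ref{setup}. For clause (b), use $\dot W_\lambda$ and $x$. The trivial condition of $\bbP_0$ is faithful to every chain of $W$-probes, so Lemma~\ref{many} applies with $\xi=0$ and $\eta=\lambda$. Given $p\in\bbP_\lambda\cap N_0$, take a common extension of $p$ and the resulting $s'$.
\end{proof}

\section{Destroying a $P$-point faithfully}

In this section $D$ is a $P$-point. Lemmas~\ref{kill} and~\ref{game} are essentially due to Shelah, as are the properness and bounding of the forcing below and the fact that it can preserve a selective ultrafilter. We give full proofs, since we need a more flexible fusion lemma.

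\begin{definition}
Consider non-empty trees $T$ without maximal nodes, consisting of finite sequences $t$ with $t(k)\in{}^k2$ for $k<|t|$. Let $\Full(T,\ell)$ be the set of $k\ge\ell$ such that, for every $t\in T$ of length $k$ and every $h\in{}^\ell2$, there is $h'\supseteq h$ with $t^\frown\langle h'\rangle\in T$.

The forcing $\bbQ_D$ consists of those $T$ with $\Full(T,\ell)\in D$ for all $\ell$, ordered by inclusion. For $t\in T$, let $T^{[t]}$ be the tree of nodes of $T$ comparable with $t$.
\end{definition}

The sets $\Full(T,\ell)$ decrease as $\ell$ grows, and every level of $T$ is finite. If $T$ is a condition, so is $T^{[t]}$. Hence the generic filter determines a sequence $g$, with $g(k)\in{}^k2$, which is a branch of all its members.

\begin{observation}\label{amalg}
Let $T\in\bbQ_D$ and $k<\omega$, and let $S_t\le T^{[t]}$ for each $t\in T$ of length $k$. Then $S=\bigcup_tS_t$ is a condition below $T$ with the same nodes of length $\le k$ as $T$. The finite set of the $S_t$ is predense below $S$.
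\end{observation}

\begin{proof}
We have $\Full(S,\ell)\supseteq\bigcap_t\Full(S_t,\ell)\setminus k$. If $S'\le S$ and $t\in S'$ has length $k$, then $(S')^{[t]}\le S_t$.
\end{proof}

\begin{lemma}\label{kill}
Let $G\subseteq\bbQ_D$ be generic over $\bV$, and let $\bV'\supseteq\bV[G]$ be a bounding extension of $\bV$. Then no $P$-point of $\bV'$ includes $D$.
\end{lemma}

\begin{proof}
Suppose $F\supseteq D$ is a $P$-point in $\bV'$. For each $i$ choose $e(i)<2$ such that
\[A_i=\{k>i:g(k)(i)=e(i)\}\in F.\]
Let $Z\in F$ be almost included in every $A_i$, and let $\varepsilon$ be a value which $e$ takes infinitely often. By bounding, there is in $\bV$ a sequence $0=i_0<i_1<\cdots$ such that for every $n$,
\[\text{some $i\in[i_n,i_{n+1})$ satisfies $e(i)=\varepsilon$ and $Z\setminus i_{n+1}\subseteq A_i$.}\tag{$*$}\]

Work in $\bV$ and let $T\in\bbQ_D$. Choose $C\in D$ included in $\Full(T,i_1)$ and almost included in every $\Full(T,i_{n+1})$. For $k\in C$, let $n(k)$ be the largest $n$ with $k\in\Full(T,i_{n+1})$. Then $k\ge i_{n(k)+1}$, and $n(k)\to\infty$ along $C$. Let $S$ consist of those $t\in T$ such that, for all $k\in C\cap|t|$, the function $t(k)$ is constantly $1-\varepsilon$ on $[i_{n(k)},i_{n(k)+1})$. This tree has no maximal nodes, and $k\in\Full(S,i_{n(k)})$ for all $k\in C$. So $S$ is a condition below $T$.

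By density, some such $S$ is in $G$. If $k\in C\cap Z$, then $(*)$ for $n(k)$ gives $i\in[i_{n(k)},i_{n(k)+1})$ with $g(k)(i)=\varepsilon$. This is impossible, as $g$ is a branch of $S$. So $C$ and $Z$ are disjoint members of $F$, a contradiction.
\end{proof}

\begin{definition}
Let $E$ be selective. In round $n$ of the game $\Game(E,D)$:
\begin{itemize}
\item[--] player I plays $A_n\in E$, and player II plays $l_n\in A_n$ larger than all earlier $l_m$;
\item[--] then I plays $C_n\in D$, and II plays a finite set $w_n\subseteq C_n$.
\end{itemize}
Player II wins if $\{l_n:n<\omega\}\in E$ and $\bigcup_nw_n\in D$.
\end{definition}

\begin{lemma}\label{game}
If $E\not\le_{\RK}D$, then player {\rm I} has no winning strategy in $\Game(E,D)$.
\end{lemma}

\begin{proof}
Fix a strategy for I. It makes only countably many different moves. Choose $A\in E$ almost included in all its moves from $E$, and $C\in D$ almost included in all its moves from $D$. Choose $0=e_0<e_1<\cdots$ with the following property. At each of the finitely many positions in which all integers played by II are below $e_j$, the strategy's move includes $A\setminus e_{j+1}$ or $C\setminus e_{j+1}$, according to the kind of move.

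Let $f(k)=j$ for $k\in[e_j,e_{j+1})$, and put $f_0=\lfloor f/2\rfloor$ and $f_1=\lfloor(f+1)/2\rfloor$. Shrink $A$ within $E$ so that $\min A\ge e_1$ and both $f_0$ and $f_1$ are one-to-one on $A$. Then $E\le_{\RK}f_i(E)$, so $f_i(E)\ne f_i(D)$ for $i<2$. We can therefore shrink $A$ within $E$ and $C$ within $D$ so that $f_i[A]\cap f_i[C]=\emptyset$ for $i<2$. Now $A\cap C=\emptyset$, and
\[|f(k)-f(k')|\ge2\quad\text{whenever $k\in A$, $k'\in A\cup C$ and $k\ne k'$.}\]

Let II play the $n$-th element of $A$ as $l_n$, and $w_n=C\cap(l_n,l_{n+1})$. If a move of II contains an integer from $[e_{j+1},e_{j+2})$, then all integers in her earlier moves are below $e_j$. So all her moves are legal. She wins, since $\bigcup_nw_n=C\setminus l_0$.
\end{proof}

\begin{lemma}\label{fusion}
Assume that $E$ is selective and $E\not\le_{\RK}D$. Let $N_0\subseteq N_1\subseteq\cdots$ be models containing $D$, and let $O_{n,l}\subseteq\bbQ_D$ for $n,l<\omega$. Suppose that for every $n$ and every $T\in\bbQ_D\cap N_n$,
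\[L_n(T)=\{l:T\text{ has an extension in }O_{n,l}\cap N_{n+1}\}\in E.\]
Then for every $T_0\in\bbQ_D\cap N_0$ there are $S\le T_0$ and $l_0<l_1<\cdots$ such that $\{l_n:n<\omega\}\in E$ and, for each $n$, some finite subset of $O_{n,l_n}\cap N_{n+1}$ is predense below $S$.
\end{lemma}

\begin{proof}
We describe a strategy for I in $\Game(E,D)$. At the start of round $n$ he has a condition $T_n\in N_n$ and a number $k_n$, with $k_0=0$. He plays the intersection of the sets $L_n(T_n^{[t]})$, over all $t\in T_n$ of length $k_n$. When II answers $l_n$, he chooses $S_t\le T_n^{[t]}$ in $O_{n,l_n}\cap N_{n+1}$ for each such $t$. He sets $T_{n+1}=\bigcup_tS_t$, which is a condition in $N_{n+1}$, and plays $\Full(T_{n+1},n)$. When II answers $w_n$, he chooses $k_{n+1}>k_n$ with $w_n\subseteq k_{n+1}$.

By Lemma~\ref{game}, II wins some play against this strategy. For this play let $S=\bigcap_nT_n$. The trees $S$ and $T_{n+1}$ have the same nodes of length $\le k_{n+1}$. Hence $\Full(S,\ell)\supseteq\bigcup_{n\ge\ell}w_n\in D$, and $S$ is a condition. The predensity follows from Observation~\ref{amalg}.
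\end{proof}

\begin{theorem}\label{QD}
Let $E$ be selective.
\begin{enumerate}
\item If $E\not\le_{\RK}D$, then $\bbQ_D$ is $E$-faithful.
\item Sacks forcing is $E$-faithful.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) First we check that $\bbQ_D$ is proper and bounding. Given a model $N\ni D$, list its dense open subsets of $\bbQ_D$ as $\langle\cI_n:n<\omega\rangle$. Apply Lemma~\ref{fusion} with $N_n=N$ and $O_{n,l}=\cI_n$. Every condition in $N$ then has an extension below which each $\cI_n\cap N$ has a finite predense subset. This gives both properties.

Now let $W$ be an ultrafilter on $\omega_1$, and let $\dot W$ be \emph{any} name for an ultrafilter on $\omega_1$ extending $W$. All models below contain $D$ and $\dot W$. We claim:

\smallskip
$(*)$ If $(N,\gamma)$ is a $W$-probe, every $T_0\in\bbQ_D\cap N$ has an extension faithful to it.

[Why? Let $\cI_n$ be as above. Choose names $\dot Y_n\in N$ for a decreasing sequence of members of $\dot W$, such that every name in $N$ for a member of $\dot W$ is forced to include some $\dot Y_n$. Put $N_n=N$ and
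\[O_{n,l}=\{T\in\cI_n:T\Vdash\gamma(l)\in\dot Y_n\}.\]
For $T\in\bbQ_D\cap N$, let $Y$ be the set of $\beta$ such that some extension of $T$ forces $\beta\in\dot Y_n$. Then $Y\in N$ and $T\Vdash\dot Y_n\subseteq Y$, so $Y\in W$. By elementarity $L_n(T)\supseteq\gamma^{-1}[Y]\in E$. The condition $S$ given by Lemma~\ref{fusion} is $(N,\bbQ_D)$-generic, and forces $\gamma(l_m)\in\dot Y_n$ for all $m\ge n$.]

\smallskip
To see that $E$ is preserved, take $W=\{Y\subseteq\omega_1:Y\cap\omega\in E\}$ and $\gamma(l)=l$. Then $(N,\gamma)$ is a probe for every model $N$ containing $E$ and $W$. By $(*)$ and density, it is forced that every subset of $\omega$ in $\dot W$ includes a member of $E$. So $\hat E$ is an ultrafilter.

Finally, let $W$ be arbitrary and let $\langle(N_n,\gamma_n):n<\omega\rangle$ be a chain. For every $l$, let $O_{n,l}$ be the set of conditions faithful to $(N_n,\gamma_n)$. By $(*)$ and elementarity, every $T\in\bbQ_D\cap N_n$ has an extension in $O_{n,l}\cap N_{n+1}$. By Lemma~\ref{fusion} and Observation~\ref{probes}(3), every condition in $N_0$ has an extension faithful to the chain.

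(2) The proof of (1) used only Lemma~\ref{fusion}, so it suffices to prove that lemma for Sacks forcing. Omit the moves from $D$. Choose $k_{n+1}$ so that every node of $T_{n+1}$ of length $k_n$ has two extensions of length $k_{n+1}$ in $T_{n+1}$. By Fact~\ref{sel}(1), some play against the resulting strategy has $\{l_n:n<\omega\}\in E$. The tree $\bigcap_nT_n$ is perfect and is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
Let $U=U(\bar B)$, with $\bar B$ given by Theorem~\ref{exists}. Selective ultrafilters exist by CH, and the trivial forcing is faithful. So $U$ is an ultrafilter by Theorem~\ref{preserve}, and it is a $Q$-point by \ref{guessing}(b). The preservation statement follows from Theorems~\ref{iteration} and~\ref{preserve}. The second paragraph of the theorem follows from Theorem~\ref{QD} and Lemma~\ref{kill}.

Suppose that $D\le_{\RK}U$ is a $P$-point, and choose a selective $E\not\le_{\RK}D$. Then $\bbQ_D$ preserves $U$, and hence preserves its image $D$. By Fact~\ref{sel}(3), $D$ generates a $P$-point in the extension. This contradicts Lemma~\ref{kill}.
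\end{proof}

\section{The model}

We need one more standard fact; see \cite{Ab} or \cite[Ch.~III, \S4]{Shf}.

\begin{fact}\label{omega2}
Assume CH, and let $\bbP_{\omega_2}$ be the limit of a CS iteration of proper forcings of size $\le\aleph_1$. Then $\bbP_{\omega_2}$ is $\aleph_2$-c.c. Each $\bbP_\alpha$ with $\alpha<\omega_2$ has a dense subset of size $\le\aleph_1$ and forces CH. If $\alpha\le\omega_2$ has uncountable cofinality, every real in $\bV[G_\alpha]$ lies in $\bV[G_\beta]$ for some $\beta<\alpha$.
\end{fact}

Let $S^2_1=\{\alpha<\omega_2:\operatorname{cf}(\alpha)=\omega_1\}$. The hypotheses of the next theorem hold in $\mathbf L$, so it implies Theorem~\ref{mainB}.

\begin{theorem}
Assume $\diamondsuit_{\aleph_1}$ and $\diamondsuit(S^2_1)$, and let $U=U(\bar B)$ for a guessing sequence $\bar B$. There is a proper, bounding, $\aleph_2$-c.c.\ forcing which forces that:
\begin{enumerate}[(a)]
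\item there is no $P$-point;
\item $U$ generates an ultrafilter, and this ultrafilter is a $Q$-point;
\item $\mathfrak u=\mathfrak d=\aleph_1$ and $2^{\aleph_0}=\aleph_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
We define a CS iteration $\langle\bbP_\alpha,\dot\bbQ_\beta:\alpha\le\omega_2,\beta<\omega_2\rangle$ with $\dot\bbQ_\alpha=\bbQ_{\dot D_\alpha}$, where $\dot D_\alpha$ is a $\bbP_\alpha$-name for a $P$-point. By induction, CH holds in each $\bV[G_\alpha]$ with $\alpha<\omega_2$. So $P$-points exist there, and $\bbQ_{D_\alpha}$ has size $\aleph_1$. It is proper and bounding by Fact~\ref{sel}(2) and Theorem~\ref{QD}.

Once $\bbP_\beta$ is defined, list a dense subset of it as $\langle p_{\beta,i}:i<\omega_1\rangle$. Also fix $\bbP_\beta$-names $\langle\dot a_{\beta,i}:i<\omega_1\rangle$ which are forced to list all subsets of $\omega$ in $\bV[G_\beta]$. By $\diamondsuit(S^2_1)$ there are sets $K_\alpha\subseteq(\alpha\times\omega_1)^2$ such that every $K\subseteq(\omega_2\times\omega_1)^2$ satisfies $K\cap(\alpha\times\omega_1)^2=K_\alpha$ for stationarily many $\alpha\in S^2_1$. For $\alpha\in S^2_1$, define in $\bV[G_\alpha]$
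\[F_\alpha=\{\dot a_\tau[G_\alpha]:(\sigma,\tau)\in K_\alpha\text{ for some $\sigma$ with }p_\sigma\in G_\alpha\}.\]
If $F_\alpha$ is a $P$-point, let $D_\alpha=F_\alpha$. In all other cases let $D_\alpha$ be any $P$-point. The limit $\bbP_{\omega_2}$ is proper, bounding and $\aleph_2$-c.c. Let $G$ be generic for it.

\medskip\noindent\textbf{Clause (a).} Suppose that $F=\dot F[G]$ is a $P$-point, and let
\[K=\{(\sigma,\tau):p_\sigma\Vdash\dot a_\tau\in\dot F\}.\]
By the chain condition and CH in the intermediate models, there is a function $\varphi:\omega_2\to\omega_2$ in $\bV$ such that for every $\beta<\omega_2$:
\begin{itemize}
\item[--] for each $i$, the statement ``$\dot a_{\beta,i}\in\dot F$'' is decided by a maximal antichain of conditions $p_\sigma$ with $\sigma\in\varphi(\beta)\times\omega_1$;
\item[--] every $\omega$-sequence of members of $F$ which lies in $\bV[G_\beta]$ has a pseudo-intersection in $F\cap\bV[G_{\varphi(\beta)}]$.
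\end{itemize}
Choose $\alpha\in S^2_1$ closed under $\varphi$ with $K\cap(\alpha\times\omega_1)^2=K_\alpha$. Every real of $\bV[G_\alpha]$ appears before stage $\alpha$. So the first property gives $F_\alpha=F\cap\bV[G_\alpha]$, and the second shows that this ultrafilter is a $P$-point in $\bV[G_\alpha]$. Thus $D_\alpha\subseteq F$. But $\bV[G]$ is a bounding extension of $\bV$, hence of $\bV[G_\alpha]$. This contradicts Lemma~\ref{kill} applied over $\bV[G_\alpha]$.

\medskip\noindent\textbf{Clause (b).} Fix $\alpha<\omega_2$. We claim that $\bbP_\alpha$ is $E$-faithful for some selective ultrafilter $E\in\bV$.

In $\bV[G_\alpha]$, consider the selective ultrafilters of $\bV$ which have the form $h(D_\xi)\cap\bV$, with $\xi<\alpha$ and $h\in{}^\omega\omega\cap\bV[G_\xi]$. There are at most $\aleph_1$ of them. By the chain condition, some family of size $\aleph_1$ in $\bV$ is forced to contain them all. By Fact~\ref{sel}(2), there is a selective $E\in\bV$ outside this family.

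We show by induction on $\xi\le\alpha$ that $\bbP_\xi$ is $E$-faithful. Suppose this holds for some $\xi<\alpha$. In $\bV[G_\xi]$, the filter $\hat E$ is a selective ultrafilter and $\hat E\cap\bV=E$. By the choice of $E$, we have $\hat E\not\le_{\RK}D_\xi$. So $\bbQ_{D_\xi}$ is $E$-faithful by Theorem~\ref{QD}. Theorem~\ref{iteration} therefore carries the induction through both successor and limit stages, and the claim follows.

By Theorem~\ref{preserve}, $U$ generates an ultrafilter in $\bV[G_\alpha]$ for every $\alpha<\omega_2$. Every subset of $\omega$ in $\bV[G]$ lies in one of these models, so $U$ generates an ultrafilter in $\bV[G]$. It is a $Q$-point by Fact~\ref{sel}(3).

\medskip\noindent\textbf{Clause (c).} Cardinals are preserved and $|U|=\aleph_1$, so $\mathfrak u=\aleph_1$. Bounding gives $\mathfrak d=\aleph_1$. Fact~\ref{omega2} gives $2^{\aleph_0}\le\aleph_2$, and CH fails by clause (a).
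\end{proof}

\end{document}
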